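\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}^{N-1}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\La}{{\mathcal L}_a}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\qed\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill\qed\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[Energy-critical equations with dipole-type potentials]{On the global behavior of solutions to energy-critical Schr\"odinger equations with dipole-type potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

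\begin{abstract}
Global well-posedness and scattering are proved for the energy-critical nonlinear Schr\"odinger equation with an anisotropic inverse-square potential, in the whole range where the associated Hardy inequality is strict. The defocusing case is treated for all data in dimension $N\geq3$, and the focusing case below the ground state level in dimension $N\geq4$. The classical space-time bound is shown to fail for strongly attractive potentials. It is replaced by the integrability in time of a Brezis-Kato truncation level.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

An electron in the field of a point dipole with direction $\mathbf d$ feels a potential proportional to $(x\cdot\mathbf d)/|x|^3$, see \cite{LL}. This potential scales like the Laplacian, and so does the energy-critical power nonlinearity. We study an evolution equation in which both are present:
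\begin{equation}\label{nls}
i\partial_tu=\La u+F(u),\qquad \La:=-\Delta-\frac{a(x/|x|)}{|x|^2},\qquad F(u):=\iota|u|^{2^*-2}u,
\end{equation}
in $\R^N$, where $N\geq3$, $2^*=\frac{2N}{N-2}$, and $a\in L^\infty(\Sp)$ is real. The sign $\iota$ is $1$ in the defocusing case and $-1$ in the focusing case.

Let $\mu_1$ be the lowest eigenvalue of $-\Delta_{\Sp}-a$, and let $\psi_1>0$ be its $L^2$-normalized eigenfunction. Throughout the paper we assume
\begin{equation}\label{pos}
\mu_1>-\Big(\frac{N-2}2\Big)^2,\quad\text{and set}\quad \nu:=\sqrt{\Big(\frac{N-2}2\Big)^2+\mu_1},\quad \sigma:=-\frac{N-2}2+\nu .
\end{equation}
Condition \eqref{pos} is necessary and sufficient for the form of $\La$ to be equivalent to the Dirichlet integral \cite[Lemma 2.5]{FMT}.

For $a=0$, defocusing solutions are global and scatter. This is due to Bourgain \cite{Bo} and Tao \cite{Tao} for radial data, and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, Ryckman and Visan \cite{RV}, and Visan \cite{Vi} in general. For the focusing equation see \cite{KV,Do}. For constant $a$, energy-subcritical powers are treated in \cite{OSY,ZZ}. At the critical power, Killip, Miao, Visan, Zhang and Zheng \cite{KMVZZ} proved defocusing scattering for $N=3$ and constant $a<\frac14-\frac1{25}$, whereas \eqref{pos} reads $a<\frac14$. Yang \cite{Y1,Y2} obtained extensions to low dimensions $N\geq4$ and to focusing problems. These works assume
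\begin{equation}\label{old}
\nu>\frac{N-2}{N+2}.
\end{equation}
They compare $\La^{1/2}$ with $\nabla$ in $L^p$ spaces \cite{KMVZZ2}, and they control solutions through the norm of $L^q(\R\times\R^N)$, where
$$
q:=\frac{2(N+2)}{N-2}.
$$
To our knowledge the problem has remained open for $0<\nu\leq\frac{N-2}{N+2}$, even for constant $a$, and it has not been solved for dipoles.

The stationary theory of Felli, Marchini and Terracini \cite{FMT} explains the obstruction. Positive stationary solutions behave like $|x|^\sigma\psi_1(x/|x|)$ at the pole, and this function is in $L^q_{\rm loc}$ exactly when \eqref{old} holds. The argument of \cite{FMT}, however, works for every $\nu>0$. The linear part is handled by separation of variables. The nonlinearity is viewed as a potential $|u|^{2^*-2}\in L^{N/2}$ and, following Brezis and Kato \cite{BK}, is cut at a level above which it is small \cite[Lemma 3.1 and Theorem 3.2]{FMT}. We carry this method over to \eqref{nls} by letting the level depend on time.

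Let $\D$ be the complex space $\mathcal D^{1,2}(\R^N)$, normed by $\|\nabla f\|_2$. We set $V:=-a(x/|x|)|x|^{-2}$ and
$$
Q(f):=\int\big(|\nabla f|^2+V|f|^2\big),\quad E(f):=\frac12Q(f)+\frac{\iota}{2^*}\|f\|_{2^*}^{2^*},\quad S=S(a):=\inf_{f\ne0}\frac{Q(f)}{\|f\|_{2^*}^2}.
$$
Translating test functions to infinity shows that $S(a)\leq S(0)$. Fix $E_*>0$, with $E_*<S^{N/2}/N$ if $\iota=-1$, and put
$$
\K:=\begin{cases}\{f\in\D:\ E(f)\leq E_*\},&\iota=1,\\ \{f\in\D:\ E(f)\leq E_*,\ Q(f)\leq S^{N/2}\},&\iota=-1.\end{cases}
$$
A \emph{weak solution} on an interval $I$ is a weakly continuous map $u:I\to\D$ which satisfies \eqref{nls} in the sense of distributions. It is \emph{strong} if $u\in C(I;\D)$.

\begin{Theorem}\label{t:main}
Let $a\in L^\infty(\Sp)$ satisfy \eqref{pos}. Assume that either $\iota=1$ and $N\geq3$, or $\iota=-1$ and $N\geq4$. Then, for every $u_0\in\K$, equation \eqref{nls} has a unique strong solution $u$ on $\R$ with $u(0)=u_0$. It takes values in $\K$, conserves the energy, and depends continuously on $u_0$, locally uniformly in time. Moreover there exist $u_\pm\in\D$ such that
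$$
\lim_{t\to\pm\infty}\big\|u(t)-e^{-it\La}u_\pm\big\|_{\D}=0 .
$$
\end{Theorem}

Since $E_*$ is arbitrary for $\iota=1$, all defocusing data in $\D$ are covered. The focusing threshold is sharp whenever $S(a)$ is attained, because a suitable multiple of a minimizer is a stationary solution with energy $S^{N/2}/N$. We do not treat the endpoint $\nu=0$, where the energy space changes.

For $\kappa>0$ and $f\in\D$ we define the \emph{Brezis-Kato level}
$$
\ell_\kappa(f):=\min\Big\{\ell\geq0:\ \big\|(|f|^{2^*-2}-\ell)^+\big\|_{N/2}\leq\kappa\Big\}.
$$
Its time integral is scale invariant and takes the place of the $L^q$ norm.

\begin{Theorem}\label{t:bound}
Under the assumptions of Theorem \ref{t:main}, all strong solutions $u,w$ with data in $\K$ satisfy
$$
\int_\R\ell_\kappa(u(t))\,dt\leq C_\kappa\quad\text{for all }\kappa>0,\qquad \sup_{t\in\R}\|u(t)-w(t)\|_2\leq C\|u(0)-w(0)\|_2 ,
$$
with constants depending only on $N$, $a$, $E_*$ and, for $C_\kappa$, on $\kappa$.
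\end{Theorem}

The last result extends the Cauchy-type formula of \cite{FMT} to the evolution. It shows that the $L^q$ bound of \cite{KMVZZ} is false when \eqref{old} fails.

\begin{Theorem}\label{t:pole}
Let $u$ be as in Theorem \ref{t:main}, with $\nu<1$ and $\La u_0+F(u_0)\in L^2(\R^N)$. Set
$$
u_1(t,r):=\int_{\Sp}u(t,r\theta)\psi_1\,d\theta,\qquad \zeta(t,r):=\int_{\Sp}\big(i\partial_tu-F(u)\big)(t,r\theta)\,\psi_1\,d\theta .
$$
Then $c(t):=\lim_{r\to0}r^{-\sigma}u_1(t,r)$ exists, is continuous in $t$, and for every $R>0$
\begin{equation}\label{cauchy}
c(t)=R^{-\sigma}u_1(t,R)+\frac1{2\nu}\int_0^R\big(s^{1-\sigma}-R^{-2\nu}s^{N-1+\sigma}\big)\zeta(t,s)\,ds .
\end{equation}
If $\nu\leq\frac{N-2}{N+2}$, there are arbitrarily small data for which $\int_{-T}^T\int_{|x|<1}|u|^q=\infty$ for all $T>0$.
\end{Theorem}

We never differentiate the equation in space, and we use neither induction on the energy nor perturbation theory in $\D$. We show instead that each concentration of $u$ is either caused by the free evolution of the datum or preceded by a comparable concentration. The resulting chains have bounded length. Far from the pole this follows from the theorems for $a=0$, and near the pole from a Morawetz inequality.

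Several ingredients come from earlier work. Time derivatives replace space derivatives in \cite{Ka,Pe}. The endpoint Strichartz estimate is used for uniqueness in \cite{CKSTT}. A time integral of a critical frequency serves as a regularity criterion for fluids in \cite{CS}. The reduction to $a=0$ far from the pole appears in \cite{KMVZZ}. The treatment of the distant past by dispersion and the selection of intervals in Lemma \ref{l:near} go back to \cite{Bo,Tao}.

\medskip\noindent{\bf Notation.}
\begin{itemize}
\item[-] $\|\cdot\|_p$ is the norm of $L^p(\R^N)$, $\langle f,g\rangle=\int f\bar g$, and $\D'$ is the dual of $\D$.
\item[-] $2_*=\frac{2N}{N+2}$, and $L^pL^r$ stands for $L^p(I;L^r(\R^N))$.
\item[-] $\chi$ is smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We write $\chi_R(x)=\chi(|x|/R)$.
\item[-] $C,c>0$ are constants depending only on $N,a,E_*$, unless stated otherwise.
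\end{itemize}

\section{Angular decomposition and linear estimates}

Let $\{\psi_j\}$ be an orthonormal basis of eigenfunctions of $-\Delta_{\Sp}-a$, with eigenvalues $\mu_j$. Set $\nu_j:=\big((\frac{N-2}2)^2+\mu_j\big)^{1/2}\geq\nu$. The radial Hardy inequality gives
\begin{equation}\label{hardy}
Q(f)\geq\nu^2\big\||x|^{-1}f\big\|_2^2,\qquad\text{hence}\qquad c\|\nabla f\|_2^2\leq Q(f)\leq C\|\nabla f\|_2^2 .
\end{equation}
Thus $\La$ is self-adjoint with form domain $H^1(\R^N)$, and its functional calculus extends to $\D$ and $\D'$. The estimates of this section are essentially those of \cite{BPST,BM}. We include proofs because $a$ is merely bounded.

\begin{Lemma}\label{l:res}
For $z\notin[0,\infty)$ we have $\big\||x|^{-1}(\La-z)^{-1}f\big\|_2\leq C\big\||x|f\big\|_2$.
\end{Lemma}

\begin{pf}
By orthogonality and density we may take $f=f_j(r)\psi_j$ with $f_j\in C_c^\infty(0,\infty)$. Write $z=-\lambda^2$ with $\alpha:=\Re\lambda>0$, and $(\La-z)^{-1}f=r^{-(N-1)/2}e^{-\lambda r}w(r)\psi_j$. Then
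$$
-w''+2\lambda w'+(\nu_j^2-\tfrac14)r^{-2}w=e^{\lambda r}r^{(N-1)/2}f_j .
$$
The function $e^{-\lambda r}w$ is a multiple of $r^{1/2}I_{\nu_j}(\lambda r)$ near $0$ and of $r^{1/2}K_{\nu_j}(\lambda r)$ near infinity. So no boundary terms arise when we multiply by $re^{-2\alpha r}\overline{w'}$ and integrate the real part. With $\varrho:=(1+2\alpha r)e^{-2\alpha r}$, we get
$$
\frac12\int_0^\infty\varrho\Big(|w'|^2+(\nu_j^2-\tfrac14)\frac{|w|^2}{r^2}\Big)dr\leq\big\||x|f\big\|_2\Big(\int_0^\infty\varrho|w'|^2dr\Big)^{1/2}.
$$
Since $\varrho'\leq0$, expanding $\int\varrho|w'-\frac w{2r}|^2\geq0$ gives $\int\varrho|w|^2r^{-2}\leq4\int\varrho|w'|^2$. The left side above is therefore at least $\frac12\min\{1,4\nu^2\}\int\varrho|w'|^2$, and the claim follows.
\end{pf}

On a time interval $I$ we use the norms
\begin{gather*}
\|z\|_X:=\|z\|_{L^\infty L^2}+\|z\|_{L^2L^{2^*}}+\big\||x|^{-1}z\big\|_{L^2L^2},\\
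\|G\|_Y:=\inf_{G=G_1+G_2+G_3}\Big(\|G_1\|_{L^1L^2}+\|G_2\|_{L^2L^{2_*}}+\big\||x|G_3\big\|_{L^2L^2}\Big).
\end{gather*}

\begin{Proposition}\label{p:str}
Let $z(t_0)\in L^2$, and let $z$ be the solution of $i\partial_tz=\La z+G$ given by Duhamel's formula. Then, uniformly in $I\ni t_0$,
$$
\|z\|_X\leq C\big(\|z(t_0)\|_2+\|G\|_Y\big).
$$
\end{Proposition}

\begin{pf}
For $a=0$ this is the endpoint estimate of Keel and Tao \cite{KT} in its Lorentz space form, together with $\||x|^{-1}g\|_2\leq C\|g\|_{L^{2^*,2}}$ and the dual inequality.

In general, Duhamel's integral is continuous from $L^1H^{-1}$ to $L^\infty H^{-1}$, so we may assume that $z(t_0)$ and $G$ are test functions. Let $z^0$ solve the problem for $a=0$ with the same data. Then $z^1:=z-z^0$ vanishes at $t_0$ and solves $i\partial_tz^1=\La z^1+Vz^0$. Lemma \ref{l:res} and Plancherel's theorem in time, applied to $e^{-\alpha|t-t_0|}z^1$ on each side of $t_0$ with $\alpha\downarrow0$, give
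$$
\big\||x|^{-1}z^1\big\|_{L^2L^2}\leq C\big\||x|Vz^0\big\|_{L^2L^2}\leq C\|z^0\|_X .
$$
Hence $\|Vz\|_Y\leq C\|z^0\|_X$. We conclude by applying the case $a=0$ to $i\partial_tz=-\Delta z+Vz+G$.
\end{pf}

\section{A Brezis-Kato type lemma for the flow}

The level $\ell_\kappa$ is finite and locally bounded on $\D$. By Fatou's lemma it is weakly sequentially lower semicontinuous, and so it is measurable along weak solutions.

\begin{Lemma}\label{l:bk}
There is $\kappa_0=\kappa_0(N,a)>0$ with the following property. Let $u,w:I\to\D$ be weakly continuous, and assume that $z:=u-w$ satisfies
$$
i\partial_tz=\La z+F(u)-F(w)+g,\qquad z(t_0)\in L^2,\quad g\in L^1L^2 .
$$
If $M:=\int_I\big(\ell_{\kappa_0}(u)+\ell_{\kappa_0}(w)\big)dt<\infty$, then
$$
\|z\|_X+\|F(u)-F(w)\|_Y\leq Ce^{CM}\big(\|z(t_0)\|_2+\|g\|_{L^1L^2}\big).
$$
The same holds, with the same $\kappa_0$, if $\La$ is replaced by $-\Delta$.
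\end{Lemma}

\begin{pf}
On compact intervals $z$ is bounded in $\D$ and in $L^2+\D'$, hence in $H^1$. It is therefore given by Duhamel's formula, and its $X$ norm there is finite. Put $b(t):=\ell_{\kappa_0}(u(t))+\ell_{\kappa_0}(w(t))$. Then
$$
|F(u)-F(w)|\leq C\big(b(t)+W\big)|z|,\qquad\text{where}\quad\|W\|_{L^\infty L^{N/2}}\leq2\kappa_0 .
$$
H\"older's inequality gives, on any subinterval,
$$
\|F(u)-F(w)\|_Y\leq C\int b(t)\|z(t)\|_2\,dt+C\kappa_0\|z\|_{L^2L^{2^*}} .
$$
For small $\kappa_0$ the last term is absorbed in Proposition \ref{p:str}. Gronwall's lemma completes the proof.
\end{pf}

From now on $\ell:=\ell_{\kappa_0}$. Lemma \ref{l:bk} shows that two weak solutions with integrable level coincide if they agree at one time. In particular, strong solutions are unique.

We also need to move the pole. Let $V_y:=V(\cdot+y)$ for $y\in\R^N$, and $V_\infty:=0$. We write $Q_y$, $E_y$, $\K_y$ and \eqref{nls}$_y$ for the objects obtained by replacing $V$ with $V_y$, always keeping the number $S=S(a)$. Lemma \ref{l:bk} applies to each of these equations, with $X$ and $Y$ translated accordingly. From $S\|f\|_{2^*}^2\leq Q_y(f)$ we get
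\begin{equation}\label{coerc}
Q_y(f)\leq NE_y(f)\qquad\text{if $\iota=1$, or if $\iota=-1$ and $Q_y(f)\leq S^{N/2}$}.
\end{equation}
Hence there are $A,\delta_0>0$ such that, for all $f\in\K_y$,
\begin{equation}\label{trap}
\|\nabla f\|_2\leq A,\qquad\text{and}\qquad \|f\|_{2^*}^{2^*-2}\leq(1-\delta_0)S\quad\text{if }\iota=-1 .
\end{equation}
A weak solution of \eqref{nls}$_y$ with values in $\K_y$ satisfies
\begin{gather}
\|u(t)-u(s)\|_{\D'}\leq C|t-s|,\qquad \|u(t)-u(s)\|_2\leq C|t-s|^{1/2},\label{lip}\\
\big|\,\|\chi_Ru(t)\|_2-\|\chi_Ru(s)\|_2\big|\leq C|t-s|/R .\label{mass}
\end{gather}
Here \eqref{lip} follows from the equation and interpolation, and \eqref{mass} follows by testing the equation with $\chi_R^2u$.

\begin{Lemma}\label{l:weak}
Let $y_n\in\R^N$ and $y_n\to y\in\R^N\cup\{\infty\}$.
\begin{itemize}
\item[(i)] If $f_n\in\K_{y_n}$ and $f_n\rightharpoonup f$ in $\D$, then $f\in\K_y$ and
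$$
E_y(f)+\tfrac1NQ_{y_n}(f_n-f)\leq E_{y_n}(f_n)+o(1).
$$
\item[(ii)] A sequence of weak solutions of \eqref{nls}$_{y_n}$ with values in $\K_{y_n}$ has a subsequence which converges, weakly in $\D$ and locally uniformly in time, to a weak solution of \eqref{nls}$_y$ with values in $\K_y$.
\end{itemize}
\end{Lemma}

\begin{pf}
For $f\in\D$ we have $V_{y_n}f\to V_yf$ in $\D'$. For finite $y$ this is the continuity of translations, and for $y=\infty$ it follows by density of test functions. Thus $Q_{y_n}(f_n)=Q_y(f)+Q_{y_n}(f_n-f)+o(1)$. By the Brezis-Lieb lemma \cite{BL}, the energy splits in the same way. If $\iota=-1$, then $Q_{y_n}(f_n-f)\leq NE_*+o(1)<S^{N/2}$ for large $n$. So \eqref{coerc} applies to $f_n-f$ and gives (i). Statement (ii) follows from \eqref{lip}, the theorems of Ascoli and Rellich, and (i).
\end{pf}

In particular, a weak solution with values in $\K$ is continuous into $\D$ at every time at which its energy has a maximum. We now construct weak solutions and control them at the pole.

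\begin{Lemma}\label{l:exist}
There is $\e=\e(N,a,E_*)\in(0,1)$ with the following property. For every $u_0\in\K$ there is a weak solution $u:\R\to\K$ with $u(0)=u_0$ and $E(u(t))\leq E(u_0)$ for all $t$, such that
\begin{equation}\label{mor}
\int_I\int_{\R^N}\frac{|u|^2}{|x|^{2+\e}}\,dx\,dt\leq C|I|^{1-\e/2}\qquad\text{for every bounded interval }I.
\end{equation}
\end{Lemma}

\begin{pf}
\emph{Step 1: approximation.} Let
$$
F_n(z):=\iota\min\{|z|^{2^*-2},n\}z,\qquad G_n(z):=\int_0^{|z|}F_n(s)\,ds,\qquad H_n(z):=\tfrac12F_n(z)\bar z-G_n(z).
$$
Then $0\leq\iota H_n(z)\leq|z|^{2^*}/N$. Choose $u_{0,n}\in H^1$ converging to $u_0$ in $\D$. Since $F_n$ is globally Lipschitz, the equation with $F_n$ in place of $F$ has a solution $u_n\in C(\R;H^1)\cap C^1(\R;H^{-1})$ with datum $u_{0,n}$, and this solution conserves $E^n:=\frac12Q+\int G_n$, see \cite[Theorem 3.3.1]{Ca}. Moreover $E^n(u_{0,n})\to E(u_0)$.

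If $\iota=1$, then $Q\leq2E^n$. If $\iota=-1$, then $E\leq E^n$, and by \eqref{coerc} and continuity $Q(u_n(t))$ cannot reach $S^{N/2}$ for large $n$. In both cases $Q(u_n(t))\leq NE_*+o(1)$. So \eqref{trap} holds for $u_n(t)$, after a slight change of $A$ and $\delta_0$. As in Lemma \ref{l:weak}, a subsequence converges to a weak solution $u$. The energy inequality and $u(t)\in\K$ follow from Fatou's lemma if $\iota=1$, and from Lemma \ref{l:weak}(i) if $\iota=-1$.

\emph{Step 2: a virial identity.} Write $w=u_n$ and $r=|x|$. For $0<\delta<R$ put
$$
\omega:=(\delta^2+r^2)^{-\e/4}\chi_R,\qquad m:=\omega^2,\qquad \xi(x):=m(r)x .
$$
We claim that $\frac d{dt}\Im\int\bar w\,\xi\cdot\nabla w=2\mathcal V$, where
\begin{multline*}
\mathcal V:=\int\Big(m\big(|\nabla w|^2+V|w|^2\big)+rm'|\partial_rw|^2\\
+\tfrac12(Nm+rm')'\Re(\bar w\,\partial_rw)+(Nm+rm')H_n(w)\Big)dx .
\end{multline*}
Let $\Phi_s$ be the flow of $\xi$, and let $\mathcal T_sf:=(\det D\Phi_s)^{1/2}f\circ\Phi_s$. This group is unitary on $L^2$ and strongly continuous on $H^1$. The equation gives
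\begin{equation}\label{vir}
\frac d{dt}\Im\langle\mathcal T_sw,w\rangle=\Re\big\langle\La w+F_n(w),\mathcal T_sw-\mathcal T_{-s}w\big\rangle .
\end{equation}
We integrate in time, divide by $s$, and let $s\to0$. The nonlinear term tends to $2\int H_n(w)\operatorname{div}\xi$. The linear term in \eqref{vir} equals $\Re(Q^0-Q^{-s})(w,\mathcal T_sw)$, where $Q^s(f,g):=Q(\mathcal T_sf,\mathcal T_sg)$. The flow preserves rays, so $V(\Phi_{-s}x)=V(x)|x|^2/|\Phi_{-s}x|^2$. A change of variables then shows that $Q^s$ is norm differentiable in $s$ as a form on $H^1$. Its derivative at $s=0$, evaluated at $w$, is twice the quadratic part of $\mathcal V$. This proves the claim.

\emph{Step 3: positivity.} We have $m'\leq0$ and
$$
r|m'|+r^2|m''|+r^2|\omega'|^2\leq C\e m+CR^{-\e},
$$
with $C$ independent of $\e$, $\delta$ and $R$. Let $Z:=\int m(|\nabla w|^2+r^{-2}|w|^2)$. The quadratic part of $\mathcal V$ equals $Q(\omega w)+O(\e Z+R^{-\e})$. By \eqref{hardy}, we also have $Z\leq CQ(\omega w)+O(\e Z+R^{-\e})$.

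Let $\e$ be small. If $\iota=1$, the nonlinear part of $\mathcal V$ is at least $-CR^{-\e}$. If $\iota=-1$, by \eqref{trap} it is at least
$$
-\int m|w|^{2^*}\geq-\|w\|_{2^*}^{2^*-2}\|\omega w\|_{2^*}^2\geq-(1-\delta_0)Q(\omega w).
$$
Hence $\mathcal V\geq cZ-CR^{-\e}$. Hardy's inequality gives $|\int\bar w\,\xi\cdot\nabla w|\leq CR^{2-\e}$, and so
$$
\int_IZ\,dt\leq C(R^{2-\e}+|I|R^{-\e}).
$$
Take $R=|I|^{1/2}$, and let $\delta\to0$ and then $n\to\infty$. This proves \eqref{mor} over $\{|x|<R\}$. On $\{|x|\geq R\}$ it follows from Hardy's inequality.
\end{pf}

\section{Behavior of solutions at concentration points}

We use the following known result for the equation without potential.

\begin{Theorem}[\cite{CKSTT,RV,Vi} for $\iota=1$; \cite{KV,Do} for $\iota=-1$]\label{t:free}
Let $a=0$, $U_0\in\D$ and $E(U_0)\leq E_*$. Assume that either $\iota=1$ and $N\geq3$, or $\iota=-1$, $N\geq4$, $E_*<S(0)^{N/2}/N$ and $\|\nabla U_0\|_2^2<S(0)^{N/2}$. Then there is a global strong solution $U$ with $U(0)=U_0$, and $\|U\|_{L^q(\R\times\R^N)}\leq C(N,E_*)$.
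\end{Theorem}

Since $S(a)\leq S(0)$, this theorem applies to all $U_0\in\K_\infty$, by \eqref{coerc}.

Let $P_k$, $k\in\Z$, be the standard Littlewood-Paley projections onto frequencies of size $2^k$. We set
$$
\beta_k(f,x):=2^{-k(N-2)/2}|P_kf(x)|,\qquad \beta_k(f):=\sup_x\beta_k(f,x).
$$
Bernstein's inequality and \eqref{lip} give
\begin{gather}
\beta_k(f)\leq C\|P_kf\|_{2^*},\qquad 4^k\beta_k(f)^q\leq C\|f\|_q^q,\label{bern}\\
|\beta_k(u(t),x)-\beta_k(u(s),x)|\leq C4^k|t-s| .\label{blip}
\end{gather}
The last bound also holds for $e^{it\Delta}f$ when $\|\nabla f\|_2\leq A$. We recall the refined Sobolev inequality \cite{GMO}
\begin{equation}\label{gmo}
\|f\|_{2^*}\leq C\|\nabla f\|_2^{1-2/N}\sup_k\beta_k(f)^{2/N}.
\end{equation}
It implies that for every $\kappa>0$ there is $\eta(\kappa)>0$ such that
\begin{equation}\label{level}
\ell_\kappa(f)\leq C\sup\{4^k:\ \beta_k(f)>\eta\}\qquad\text{if }\|\nabla f\|_2\leq A\text{ and }\eta\leq\eta(\kappa),
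\end{equation}
where $\sup\emptyset=0$. Indeed, suppose that $\beta_j(f)\leq\eta$ for all $j>k$. Then $|P_{\leq k}f|^{2^*-2}\leq C4^k$, while $\|P_{>k}f\|_{2^*}\leq C\eta^{2/N}$ by \eqref{gmo}.

In this section we fix $\eta\leq\eta(\kappa_0)$, and constants may depend on $\eta$. A strong solution $u:[0,T]\to\K$ is called \emph{admissible} if it satisfies \eqref{mor} for all $I\subset[0,T]$. Our aim is the following estimate.

\begin{Proposition}\label{p:count}
Every admissible solution satisfies, with $C$ independent of $u$ and $T$,
$$
\sum_{k\in\Z}4^k\,\big|\{t\in[0,T]:\ \beta_k(u(t))>\eta\}\big|\leq C .
$$
\end{Proposition}

A \emph{bubble} of $u$ is a triple $(t_0,x_0,k)\in[0,T]\times\R^N\times\Z$ such that $\beta_k(u(t_0),x_0)>\eta$. The \emph{rescaling} of $u$ at this bubble is the function
$$
(t,x)\mapsto2^{-k(N-2)/2}u(t_0+4^{-k}t,\,x_0+2^{-k}x).
$$
It solves \eqref{nls}$_y$ with $y=2^kx_0$, takes values in $\K_y$, and has $(0,0,0)$ as a bubble.

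\begin{Lemma}\label{l:pred}
There is an integer $K$ with the following property. Let $u$ be admissible and $v(t):=e^{it\Delta}u(0)$. For every bubble $(t,x,k)$ of $u$, at least one of the following holds:
\begin{itemize}
\item[(a)] $\beta_{k'}(v(t))>1/K$ for some $k'$ with $|k'-k|\leq K$;
\item[(b)] $u$ has a bubble $(t',x',k')$ such that
$$
|k'-k|\leq K,\qquad |x'-x|\leq K2^{-k},\qquad 4^{-k}\leq t-t'\leq K4^{-k}.
$$
\end{itemize}
\end{Lemma}

\begin{pf}
Suppose that for each $K=n$ both alternatives fail at some bubble of some solution. Rescaling, we obtain solutions $u_n$ of \eqref{nls}$_{y_n}$ on intervals $[T_n,0]$ with $\beta_0(u_n(0),0)>\eta$. Since (a) fails,
$$
f_n:=e^{-iT_n\Delta}u_n(T_n)\rightharpoonup0\quad\text{in }\D .
$$
Along a subsequence $y_n\to y\in\R^N\cup\{\infty\}$, $T_n\to T_\infty\in[-\infty,0]$, and $u_n(0)\rightharpoonup U_0\neq0$. If $T_\infty$ is finite, then $u_n(T_n)\rightharpoonup0$. By Rellich's theorem and \eqref{mass}, $\|\chi_RU_0\|_2\leq C|T_\infty|/R$ for all $R$, which is impossible. Hence $T_\infty=-\infty$.

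By Lemma \ref{l:weak}, $u_n$ converges to a weak solution $U:(-\infty,0]\to\K_y$ with $U(0)=U_0$. Since (b) fails, $\beta_k(U(t))\leq\eta$ for all $k$ and all $t\leq-1$. Thus \eqref{level} gives
\begin{equation}\label{quiet}
\ell(U(t))=0\qquad\text{for }t\leq-1 .
\end{equation}
Fix $h>0$, and put $z_n(t):=u_n(t)-u_n(t-h)$ and $z(t):=U(t)-U(t-h)$.

\medskip\noindent{\bf Claim:} $e^{-it\Delta}z(t)\rightharpoonup0$ in $L^2$ as $t\to-\infty$.

By \eqref{lip}, $\|z_n(t)\|_{H^1}\leq C_h$. Moreover $i\partial_tz_n=-\Delta z_n+g_n$, where
$$
g_n:=V_{y_n}z_n+F(u_n(t))-F(u_n(t-h)).
$$
Let $\frac1p=\frac12+\frac5{4N}$. We check that $\|g_n(t)\|_p\leq C_h$. The nonlinear term is bounded by the product of a function in $L^{N/2}$ and of $|z_n|\in L^s$, where $\frac1s=\frac12-\frac3{4N}$ and so $2<s<2^*$. On $\{|x+y_n|<1\}$, the potential term is bounded by the product of $|x+y_n|^{-1}\in L^{4N/5}$ and $|x+y_n|^{-1}|z_n|\in L^2$. Outside this ball, it is bounded by the product of $|x+y_n|^{-2}\in L^{4N/5}$ and $|z_n|\in L^2$.

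Let $\phi\in C_c^\infty(\R^N)$. The free dispersive estimate gives $\|e^{is\Delta}\phi\|_{p'}\leq C_\phi|s|^{-5/4}$. Hence, for $T_n+h\leq t<0$,
\begin{equation}\label{past}
\big|\langle z_n(t),e^{it\Delta}\phi\rangle-\langle z_n(T_n+h),e^{i(T_n+h)\Delta}\phi\rangle\big|\leq C_{h,\phi}|t|^{-1/4}.
\end{equation}
To estimate the second pairing, we note that by the inequalities of Hardy and H\"older
$$
\big|\langle V_{y_n}u_n+F(u_n),e^{is\Delta}\phi\rangle\big|\leq C\|\phi\|_2^{1-2/N}\|e^{is\Delta}\phi\|_\infty^{2/N}\leq C_\phi|s|^{-1}.
$$
Integrating over $[T_n,T_n+h]$, we find that the second pairing in \eqref{past} equals
$$
\langle f_n,\phi-e^{ih\Delta}\phi\rangle+O(|T_n|^{-1}),
$$
which tends to $0$. Therefore $|\langle e^{-it\Delta}z(t),\phi\rangle|\leq C_{h,\phi}|t|^{-1/4}$, and the claim follows.

\medskip
By \eqref{quiet} and Lemma \ref{l:bk}, the function $V_yz+F(U)-F(U(\cdot-h))$ has finite $Y$ norm on $(-\infty,-1]$. By Proposition \ref{p:str} with $a=0$, $e^{-it\Delta}z(t)$ converges strongly in $L^2$ as $t\to-\infty$. The limit is $0$ by the claim. Applying Lemma \ref{l:bk} again, with $t_0\to-\infty$, we get $z=0$ on $(-\infty,-1]$.

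As $h$ is arbitrary, $U$ is stationary on $(-\infty,-1]$. There $Q_y(U)+\iota\|U\|_{2^*}^{2^*}=0$, and so $U=0$ by \eqref{trap}. Now \eqref{mass} gives $U_0=0$, a contradiction.
\end{pf}

A bubble as in (b) is called a \emph{predecessor} of $(t,x,k)$. A \emph{chain} of length $J$ is a sequence of bubbles $(t_j,x_j,k_j)$, $1\leq j\leq J$, in which each term after the first is a predecessor of the previous one. We say that the first term \emph{starts} the chain.

\begin{Lemma}\label{l:short}
There are constants $M$ and $C_J$, $J\geq1$, with the following property. For every admissible $u$ there are at most $M$ pairs $(s_i,m_i)\in\R\times\Z$ such that each bubble $(t,x,k)$ which starts no chain of length $J$ satisfies, for some $i$,
$$
|k-m_i|\leq C_J,\qquad |t-s_i|\leq C_J4^{-m_i}.
$$
\end{Lemma}

\begin{pf}
By \eqref{bern} and the free endpoint Strichartz estimate,
$$
\sum_k4^k\int_\R\beta_k(v(t))^2\,dt\leq C\sum_k4^k\|P_ku(0)\|_2^2\leq C .
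$$
For each $k$ choose a maximal $4^{-k}$-separated subset of $\{s:\beta_k(v(s))>1/K\}$. By \eqref{blip}, each chosen point contributes at least $c$ to the sum above. So there are at most $M$ chosen pairs $(s,k)$ in total, and we call them $(s_i,m_i)$.

If a bubble starts no chain of length $J$, then in fewer than $J$ steps we pass from it to a bubble without predecessor. Alternative (a) holds for the latter. The bounds in (a) and (b) give the conclusion.
\end{pf}

Long chains can only occur near the pole. To prove this we must know that a certain weak limit is a strong solution. We ensure it by rescaling at an almost extremal bubble.

\begin{Lemma}\label{l:far}
There are $J_0\geq2$ and $R_0$ such that, for admissible solutions, every bubble $(t,x,k)$ which starts a chain of length $J_0$ satisfies $2^k|x|\leq R_0$.
\end{Lemma}

\begin{pf}
Let $J_0\geq2$ be fixed; it will be chosen below. For an admissible $u$, let $R(u)$ be the supremum of $2^k|x|$ over the bubbles which start a chain of length $J_0$. It is finite, because $u([0,T])$ is compact in $\D$, so that $|k|$ and $|x|$ are bounded on the set of bubbles.

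Suppose that $R_n:=R(\tilde u_n)\to\infty$ for a sequence of admissible solutions $\tilde u_n$. Choose such a bubble of $\tilde u_n$ with $2^k|x|\geq R_n/2$, and let $u_n:[T_n,0]\to\K_{y_n}$ be the rescaling at it. Then $|y_n|\geq R_n/2$ and $T_n\leq-1$. Along a subsequence $T_n\to T_\infty$, and $u_n$ converges to a weak solution $U:(T_\infty,0]\to\K_\infty$ of the equation without potential.

Let $\mathcal J$ be the set of $j\geq2$ such that $\beta_j(U(t),x)>\eta$ for some $(t,x)$. For such $(t,x,j)$ and large $n$, the triple $(t,x,j)$ is a bubble of $u_n$, and $2^j|x+y_n|>R_n$. By the definition of $R_n$, the corresponding bubble of $\tilde u_n$ starts no chain of length $J_0$. Lemma \ref{l:short} then shows that every finite subset of $\mathcal J$ is covered by $M$ intervals of length $2C_{J_0}$. Hence $\mathcal J$ is finite, and $\ell(U(t))$ is bounded by \eqref{level}. By Lemma \ref{l:bk}, $U$ coincides with the solution of Theorem \ref{t:free} with datum $U(0)$. Thus $\|U\|_{L^q}\leq C$, with $C$ independent of $J_0$.

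The parameters of the rescaled chains are bounded, so along a subsequence they converge to triples $(t_j,x_j,k_j)$, $1\leq j\leq J_0$. For $j<J_0$ we have
$$
t_j-t_{j+1}\geq4^{-k_j},\qquad \beta_{k_j}(U(t_j))\geq\eta .
$$
By \eqref{blip} and \eqref{bern}, $\int_{t_{j+1}}^{t_j}\|U(t)\|_q^q\,dt\geq c$, with $c$ independent of $J_0$. Hence $c(J_0-1)\leq C$. This is a contradiction once $J_0$ is chosen large enough.
\end{pf}

\begin{Lemma}\label{l:near}
There is $J_*$ such that no admissible solution has a chain of length $J_*$.
\end{Lemma}

\begin{pf}
Consider a chain of length $J+J_0$; we shall bound $J$. For $j\leq J$ let $I_j:=[t_{j+1},t_j]$. Then $4^{-k_j}\leq|I_j|\leq K4^{-k_j}$, and $2^{k_j}|x_j|\leq R_0$ by Lemma \ref{l:far}.

The kernel of $P_0$ is a Schwartz function and $\|u(t_j)\|_{2^*}\leq C$. Hence, for a large constant $R_1$, the region $\{|x-x_j|>R_12^{-k_j}\}$ contributes at most $\eta/2$ to $\beta_{k_j}(u(t_j),x_j)$. The Cauchy-Schwarz inequality on the remaining ball gives
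$$
\int_{|x|\leq C|I_j|^{1/2}}|u(t_j)|^2\,dx\geq c|I_j| .
$$
We now use \eqref{mass} with a large multiple of $|I_j|^{1/2}$ as radius, together with the bound $\int_{|x|<\rho}|u|^2\leq C\rho^2$. We find that for every $D\geq1$ there is $L_D>1$ such that
\begin{equation}\label{ann}
\int_{L_D^{-1}|I_j|^{1/2}\leq|x|\leq L_D|I_j|^{1/2}}|u(t)|^2\,dx\geq c|I_j|\qquad\text{whenever }|t-t_j|\leq D|I_j| .
\end{equation}

Call \emph{block} a union $B$ of consecutive intervals $I_j$. From \eqref{ann} with $D=1$ and from \eqref{mor},
$$
\sum_{I_j\subset B}|I_j|^{1-\e/2}\leq C|B|^{1-\e/2}.
$$
Since $\sum_{I_j\subset B}|I_j|=|B|$, there is a constant $\vartheta\in(0,1)$ such that every block $B$ contains some $I_j$ with $|I_j|\geq\vartheta|B|$.

Let $B_1$ be the union of all $J$ intervals. Given $B_i$, choose $I_{j_i}\subset B_i$ with $|I_{j_i}|\geq\vartheta|B_i|$. Remove from $B_i$ all intervals of length at least $\vartheta|B_i|/2$; there are at most $2/\vartheta$ of them. Let $B_{i+1}$ be a remaining block with the largest number of intervals. If $B_i$ has $n_i$ intervals, then
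$$
n_{i+1}\geq\frac{n_i-2/\vartheta}{1+2/\vartheta}.
$$
So the construction produces blocks $B_1\supset\dots\supset B_m$, where $m\to\infty$ as $J\to\infty$. By construction $|I_{j_{i+1}}|\leq|I_{j_i}|/2$.

Take $t_*\in B_m$. Then $|t_*-t_{j_i}|\leq|B_i|\leq|I_{j_i}|/\vartheta$ for all $i\leq m$. The annuli in \eqref{ann}, for $D=1/\vartheta$ and $j=j_1,\dots,j_m$, have bounded overlap. Therefore
$$
cm\leq\int|x|^{-2}|u(t_*)|^2\,dx\leq C,
$$
which bounds $J$.
\end{pf}

\begin{pfn}{Proposition \ref{p:count}}
By Lemma \ref{l:near}, Lemma \ref{l:short} with $J=J_*$ applies to every bubble. Each pair $(s_i,m_i)$ contributes at most $2C_{J_*}(2C_{J_*}+1)4^{C_{J_*}}$ to the sum.
\end{pfn}

\section{Behavior of solutions for large times}

\begin{pfn}{Theorem \ref{t:bound} and of the well-posedness in Theorem \ref{t:main}}
Let $u$ be given by Lemma \ref{l:exist}, and let
$$
\mathcal O:=\{t:\ E(u(t))=E(u_0)\}.
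$$
We first show that $\mathcal O$ is open and that $u$ is continuous on it. If $t_0\in\mathcal O$, then $u$ is continuous at $t_0$ by Lemma \ref{l:weak}(i). So $\ell(u)$ is bounded on an open interval $I\ni t_0$. For $t_1\in I$, let $w$ be a solution from Lemma \ref{l:exist} with datum $u(t_1)$ at time $t_1$. It is continuous at $t_1$, so $u=w$ near $t_1$ by Lemma \ref{l:bk}. Hence $u$ is continuous at $t_1$, and $E(u(\cdot))$ has a local maximum there. A continuous function with a local maximum at every point of an interval is constant. Thus $I\subset\mathcal O$.

Let $(T_-,T_+)$ be the component of $\mathcal O$ containing $0$. Up to a time translation, $u$ is admissible on each compact subinterval. Proposition \ref{p:count} and \eqref{level} give
$$
\int_{T_-}^{T_+}\ell_\kappa(u(t))\,dt\leq C_\kappa\qquad\text{for every }\kappa>0 .
$$
Suppose that $T_+<\infty$, and let $w$ be a solution from Lemma \ref{l:exist} with datum $u(T_+)$ at time $T_+$. By the first part, $w$ is strong and has constant energy near $T_+$. By Lemma \ref{l:bk}, $u=w$ on a left neighborhood of $T_+$. Then $T_+\in\mathcal O$, a contradiction. The same argument applies to $T_-$.

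So $u$ is a global strong solution with constant energy, and the first bound of Theorem \ref{t:bound} holds. Uniqueness and the second bound follow from Lemma \ref{l:bk}.

Finally let $u_{0,n}\to u_0$ in $\K$, and let $u_n$ be the corresponding solutions. By Lemma \ref{l:weak}, every subsequence has a further subsequence converging to a weak solution $U:\R\to\K$ with $U(0)=u_0$ and $E(U(t))\leq E(u_0)$. The set $\{t:U(t)=u(t)\}$ is closed. It is also open, because $U$ is continuous at each of its points and Lemma \ref{l:bk} applies. Hence $U=u$. If $t_n\to t$, then $u_n(t_n)\rightharpoonup u(t)$ and the energies converge. By Lemma \ref{l:weak}(i), the convergence is strong.
\end{pfn}

\begin{Lemma}\label{l:reg}
Let $u$ be the strong solution with datum $u_0\in\K$.
\begin{itemize}
\item[(i)] $\|u(t)\|_{2^*}\to0$ as $|t|\to\infty$.
\item[(ii)] If $g_0:=\La u_0+F(u_0)\in L^2$, then $\|\La u(t)+F(u(t))\|_2\leq C\|g_0\|_2$ for all $t$.
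\end{itemize}
\end{Lemma}

\begin{pf}
If (i) fails, say as $t\to+\infty$, then by \eqref{gmo} there are $\eta\leq\eta(\kappa_0)$, $t_n\to\infty$ and $k_n$ with $\beta_{k_n}(u(t_n))>2\eta$. By \eqref{blip},
$$
\sum_k4^k|\{t\geq t_n:\beta_k(u(t))>\eta\}|\geq c\qquad\text{for all }n .
$$
This contradicts Proposition \ref{p:count}, by which the sum over all times is finite.

For (ii), apply Lemma \ref{l:bk} on $[0,h]$ to $u$ and the constant function $u_0$, with $g=g_0$. For small $h$ we get $\|u(h)-u_0\|_2\leq Ch\|g_0\|_2$. Theorem \ref{t:bound} then gives $\|u(t+h)-u(t)\|_2\leq Ch\|g_0\|_2$ for all $t$. Divide by $h$ and let $h\to0$.
\end{pf}

\begin{pfn}{the scattering in Theorem \ref{t:main}}
We treat $t\to+\infty$; the other limit is analogous. Write $\|f\|_Q:=Q(f)^{1/2}$, and let $\Pi_B$ be the spectral projection of $\La$ on $B\subset(0,\infty)$. By Lemma \ref{l:reg}(i), $F(u(t))\to0$ in $\D'$. The following three steps show that $e^{it\La}u(t)$ is a Cauchy family in $\D$.

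\medskip\noindent\emph{Step 1: $\Pi e^{it\La}u(t)$ converges in $\D$ for $\Pi=\Pi_{[\alpha,\beta]}$, $0<\alpha<\beta<\infty$.}
Let $h=1/\beta$ and $z(t):=u(t+h)-u(t)$. By Lemma \ref{l:bk}, $F(u(\cdot+h))-F(u)$ has finite $Y$ norm on $\R$. By Proposition \ref{p:str}, $e^{it\La}z(t)$ converges in $L^2$. Duhamel's formula on $[t,t+h]$ gives
$$
\Pi e^{it\La}z(t)=(e^{-ih\La}-1)\,\Pi e^{it\La}u(t)+o(1).
$$
The function $e^{-ih\lambda}-1$ does not vanish on $[\alpha,\beta]$, and the claim follows.

\medskip\noindent\emph{Step 2: $\sup_t\|\Pi_{(0,\alpha)}u(t)\|_Q\to0$ as $\alpha\to0$.}
For small $\gamma>0$, the function $w_0:=\Pi_{(0,\gamma)}u_0$ lies in $\K$, and $u_0-w_0\in L^2$. Let $w$ be the solution with datum $w_0$. By \eqref{coerc} and Theorem \ref{t:bound},
$$
\|\Pi_{(0,\alpha)}u(t)\|_Q\leq\|w(t)\|_Q+\alpha^{1/2}\|u(t)-w(t)\|_2\leq C\|w_0\|_Q+C\alpha^{1/2}\|u_0-w_0\|_2 .
$$
Let $\alpha\to0$ and then $\gamma\to0$.

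\medskip\noindent\emph{Step 3: $\limsup_{t\to\infty}\|\Pi_{(\beta,\infty)}u(t)\|_Q\to0$ as $\beta\to\infty$.}
For $\tau>0$ we minimize
$$
E(f)+\frac1{2\tau}\|f-u_0\|_2^2
$$
over $f\in\D$, with the constraint $Q(f)\leq S^{N/2}$ if $\iota=-1$. The infimum is at most $E(u_0)$, so a minimizing sequence can be taken in $\K$. By Lemma \ref{l:weak}(i) there is a minimizer $w_0\in\K$. By \eqref{coerc} the constraint is inactive, so
$$
\La w_0+F(w_0)=\frac{u_0-w_0}\tau\in L^2 .
$$
As $\tau\to0$ we have $w_0\rightharpoonup u_0$. Lemma \ref{l:weak}(i) then yields $E(w_0)\to E(u_0)$ and $\|u_0-w_0\|_2^2/\tau\to0$.

Let $w$ be the solution with datum $w_0$. By Lemma \ref{l:reg},
\begin{equation}\label{Lw}
\La w(t)=g(t)-F(w(t)),\qquad \|g(t)\|_2\leq C\frac{\|u_0-w_0\|_2}\tau,\qquad F(w(t))\to0\text{ in }\D'.
\end{equation}
In the identity $Q(u-w)=Q(u)-Q(w)-2\Re\langle\La w,u-w\rangle$ we use \eqref{Lw}, conservation of energy, Lemma \ref{l:reg}(i) and Theorem \ref{t:bound}. This gives
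$$
\limsup_{t\to\infty}Q(u(t)-w(t))\leq2\big(E(u_0)-E(w_0)\big)+C\frac{\|u_0-w_0\|_2^2}\tau ,
$$
and the right side tends to $0$ with $\tau$. Again by \eqref{Lw},
$$
\limsup_{t\to\infty}\|\Pi_{(\beta,\infty)}w(t)\|_Q\leq C\beta^{-1/2}\frac{\|u_0-w_0\|_2}\tau .
$$
Letting $\beta\to\infty$ and then $\tau\to0$ completes the proof.
\end{pfn}

\begin{remark}\rm
The restriction $N\geq4$ for $\iota=-1$ enters only through Theorem \ref{t:free}. For $N=3$, the proofs give the same conclusions at every level $E_*<S(a)^{3/2}/3$ at which the bound of Theorem \ref{t:free} holds. We do not prove that bound here.
\end{remark}

\section{Behavior of solutions at the singularity}

We follow the two steps of \cite{FMT}. A Brezis-Kato estimate first improves the decay at the pole. The equation for the first Fourier coefficient is then integrated as in \cite[Lemma 4.3]{FMT}.

\medskip
\begin{pfn}{Theorem \ref{t:pole}}
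Let $t$ vary in a compact interval. Constants may depend on this interval and on $u$. By Lemma \ref{l:reg}(ii), $\La u=g-F(u)$, where $g=i\partial_tu$ is bounded in $L^2$.

Fix $\gamma$ with $\frac\nu{2^*-1}<\gamma<\nu$, and let $\omega:=(\delta^2+|x|^2)^{-\gamma/2}\chi_\rho$. We test the equation with $\omega^2u$. Using \eqref{hardy} and $\gamma<1$, we obtain, uniformly in $\delta\in(0,1)$,
$$
\Big(1-\frac{\gamma^2}{\nu^2}\Big)Q(\omega u)\leq C_\rho+C_\rho Q(\omega u)^{1/2}+S^{-1}\|u\|_{L^{2^*}(|x|<2\rho)}^{2^*-2}\,Q(\omega u).
$$
For small $\rho$ the last term is absorbed, uniformly in $t$, because the orbit is compact in $\D$. Letting $\delta\to0$, we get $\||x|^{-\gamma}u\|_{L^{2^*}(|x|<\rho)}\leq C$. H\"older's inequality then gives, for $s<\rho$,
$$
\int_{s/2<|x|<s}|x|^{2-N-\sigma}\big(|g|+|F(u)|\big)\,dx\leq C\big(s^{1-\nu}+s^{(2^*-1)\gamma-\nu}\big).
$$
Both exponents are positive and $\psi_1$ is bounded. Hence, for some $b>0$ and all $r<\rho$,
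\begin{equation}\label{zeta}
\int_0^rs^{1-\sigma}|\zeta(t,s)|\,ds\leq Cr^b .
\end{equation}

The function $\phi:=r^{-\sigma}u_1$ solves $-(r^{1+2\nu}\phi')'=r^{N-1+\sigma}\zeta$. By \eqref{zeta}, $r^{1+2\nu}\phi'$ has a limit as $r\to0$. The limit is $0$, since otherwise $|u_1|\geq cr^{\sigma-2\nu}$ near $0$, in contradiction with $|x|^{-1}u\in L^2$. Thus
$$
\phi'(t,r)=-r^{-1-2\nu}\int_0^rs^{N-1+\sigma}\zeta(t,s)\,ds,\qquad |\phi'(t,r)|\leq Cr^{b-1}\quad\text{for }r<\rho .
$$
It follows that $\phi(t,r)\to c(t)$ as $r\to0$, locally uniformly in $t$. For fixed $r$, $\phi(t,r)$ is continuous in $t$ by the trace theorem, so $c$ is continuous. Integrating $\phi'$ over $(0,R)$ gives \eqref{cauchy}.

Now let $\nu\leq\frac{N-2}{N+2}$, which is equivalent to $\sigma q\leq-N$. Take a small nonnegative $g_0\in C_c^\infty(\R^N\setminus\{0\})$, not identically zero. By the contraction principle, $\La u_0+F(u_0)=g_0$ has a small real solution $u_0\in\K$. Testing with its negative part shows that $u_0\geq0$, and $u_0>0$ outside the origin by the strong maximum principle.

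Near $0$, $u_0$ solves the stationary equation. By \cite[Theorem 1.3]{FMT} and the two-sided bound in the proof of \cite[Theorem 1.1]{FMT}, $u_0/|x|^\sigma$ lies between two positive constants near $0$. Hence $c(0)>0$, and $c(t)\neq0$ for small $|t|$. For these $t$ and small $r$, the integral $\int_{\Sp}|u(t,r\theta)|^q\,d\theta$ is bounded below by a positive multiple of $r^{\sigma q}$. Therefore $\int_{|x|<1}|u(t)|^q\,dx=\infty$.
\end{pfn}

\end{document}
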